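\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{Co}[mainthm]{Corollary}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{definition*}{Definition}
\newtheorem*{Question*}{Question}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\diff{\operatorname{Diff}}
\def\cost{\operatorname{cost}}
\def\Jac{\operatorname{Jac}}
\def\vol{\operatorname{vol}}
\def\supp{\operatorname{supp}}
\def\Id{\operatorname{Id}}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cN{\mathcal N}
\def\cL{\mathcal L}
\def\EE{\mathbb E}
\def\bm{\mathbf m}

\begin{document}
\title{Ergodic measures of large entropy are hyperbolic for an open and dense set of $C^1$ diffeomorphisms}
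\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold, we find a $C^1$ open and dense set of diffeomorphisms for which the entropies of the non-hyperbolic ergodic measures are bounded away from the topological entropy. No domination is assumed, and a measure of maximal entropy need not exist. This settles, in the $C^1$ topology, two questions of D.~Yang and J.~Zhang.
\end{abstract}

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed connected Riemannian manifold $M$ of dimension $d$. An ergodic measure of $f$ is \emph{hyperbolic} when none of its Lyapunov exponents vanishes. It is \emph{$\delta$-hyperbolic} when none of them lies in $[-\delta,\delta]$.

Non-hyperbolic ergodic measures cannot always be removed by a perturbation: there are open sets of diffeomorphisms which have such measures, even with positive entropy \cite{BBD}. For a class of partially hyperbolic systems, D.~Yang and J.~Zhang \cite{YZ} approximated these measures by horseshoes. They then asked how the entropy is shared between the two kinds of measures for general diffeomorphisms.
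\begin{itemize}
\item[(Q1)] For a generic diffeomorphism, do the hyperbolic ergodic measures carry the whole topological entropy?
\item[(Q2)] Can the non-hyperbolic ergodic measures carry the whole topological entropy throughout an open, or a locally generic, subset of $\diff^1(M)$?
\end{itemize}
We answer both questions in $\diff^1(M)$, for every $M$.

\begin{mainthm}\label{thmA}
There is an open and dense subset $\cV(M)$ of $\diff^1(M)$ with the following property. Each $f\in\cV(M)$ has a $C^1$ neighborhood $\cU$ and a constant $\delta>0$ such that, for every $g\in\cU$ and every ergodic measure $\mu$ of $g$,
$$h_\mu(g)>h_{top}(g)-\delta\quad\Longrightarrow\quad \mu\text{ is $\delta$-hyperbolic}.$$
\end{mainthm}

Thus, although uniform hyperbolicity is not dense, hyperbolicity at the level of large entropy is $C^1$ open and dense.

Let us compare this with earlier results. On surfaces, Ruelle's inequality shows that every ergodic measure of positive entropy is hyperbolic. In higher dimension, hyperbolicity of the measures of large or maximal entropy was known under additional assumptions:
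\begin{itemize}
\item for partially hyperbolic diffeomorphisms whose center leaves are circles, outside a rigid case \cite{RRTU,TY} (see \cite{GTY} for the $C^1$ setting);
\item near time-one maps of Anosov flows, again outside a rigid case \cite{BFT,CP};
\item under strict inequalities between the entropy and lower-dimensional growth rates \cite{Bu,MP,BLT}.
\end{itemize}
The first two items rely on the invariance principle \cite{AV} and on the global geometry of a one-dimensional center foliation. At the opposite end, Buzzi, Crovisier and Fisher \cite{BCF} showed that a $C^1$-generic diffeomorphism has horseshoes approximating in entropy each ergodic measure whose support has no dominated splitting at all. This gives no upper bound for the entropy of non-hyperbolic measures. For the possible values of that entropy when the center is one-dimensional, see \cite{DGRZ}.

The variational principle and the ergodic decomposition give the following consequence of Theorem~\ref{thmA}.

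\begin{Co}\label{coB}
For every $f\in\cV(M)$,
$$\sup_{\mu\text{ ergodic, non-hyperbolic}}h_\mu(f)\;<\;h_{top}(f)\;=\sup_{\mu\text{ ergodic, hyperbolic}}h_\mu(f),$$
with $\sup\emptyset=-\infty$, and every measure of maximal entropy has non-zero exponents almost everywhere. In particular, in $\diff^1(M)$ the answer to (Q1) is positive, and the answer to both forms of (Q2) is negative.
\end{Co}

The main difficulty is that, without domination, $C^1$ perturbations create entropy at arbitrarily small scales. This helps the non-hyperbolic measures as well as the hyperbolic ones. We distinguish three situations, according to the domination between a small exponent and its neighbors.

If there is no domination on either side, we gain entropy by moving the derivative \emph{tangentially} to a sphere centered at the initial diffeomorphism. This could be repeated until the entropy exceeds its a priori bound, so the situation is not persistent. If there is domination on exactly one side, we gain entropy by a perturbation which does not help the non-hyperbolic measures. If there is domination on both sides, no gain need be possible. In that case a random perturbation lowers the entropy of all non-hyperbolic measures at once.

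Several ideas come from earlier work. Realizable sequences and the exchange of directions are due to Ma\~n\'e, Bochi and Viana \cite{Bo,BV}, and linearization along towers is used in \cite{AB}. The creation of entropy from a lack of domination goes back to \cite{Ne,BCF}. Our choice of returns is that of the ergodic closing lemma \cite{Ma}, and Lemma~\ref{l.convex} is in the spirit of \cite{Ba}.

Our perturbations are small only in the $C^1$ topology, and they do not preserve volume. This leaves the following problem.

\begin{Question*}
Does Theorem~\ref{thmA} hold among volume-preserving diffeomorphisms?
\end{Question*}

\section{Preliminary}

This section fixes the notation and gathers the known results that we need. When the map is understood, $y_i$ is the $i$-th iterate of $y$. For a linear map $A$, we write $\bm(A)$ for its conorm, $\wedge^jA$ for its exterior powers, and $\|\wedge A\|=\max_{0\le j\le d}\|\wedge^jA\|$. The sum of the positive exponents of $\mu$, with multiplicity, is $\lambda^+(\mu)$.

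\subsection{Entropy}

We will bound the entropy from below through the quantity
$$h_*(f)=\sup_{\mathcal W}\ \inf_{g\in\mathcal W}h_{top}(g),$$
where $\mathcal W$ ranges over the $C^0$ neighborhoods of $f$ in $\diff^1(M)$. One has $h_*\le h_{top}$, and $h_*$ is lower semi-continuous for the $C^0$ topology, hence also for the $C^1$ topology.

A set is \emph{$(n,\rho)$-separated} if any two of its points are more than $\rho$ apart at some time in $[0,n]$. The next lemma follows from the Brin--Katok formula \cite{BK} and Egorov's theorem.

\begin{lemma}\label{l.BK}
Let $\mu$ be ergodic and $\delta>0$. Every set of positive measure contains a compact set $G$ of positive measure such that, for some $\rho>0$ and all large $n$, each measurable $Y\subset G$ contains an $(n,\rho)$-separated set with at least $\mu(Y)e^{n(h_\mu(f)-\delta)}$ points.
\end{lemma}

\begin{lemma}\label{l.cover}
Given $f$ and $\rho,\delta>0$, there are $C_\delta$ and a $C^0$ neighborhood of $f$ with the following property. For any $g_0,\dots,g_{n-1}$ in this neighborhood, $M$ is covered by at most $C_\delta e^{n(h_{top}(f)+\delta)}$ sets whose images under $g_{i-1}\circ\dots\circ g_0$, $0\le i\le n$, have diameter at most $\rho/2$.
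\end{lemma}
\begin{proof}
For one large $n_0$, take such a cover for $f$, with $\rho/4$ in place of $\rho/2$ and with at most $e^{n_0(h_{top}(f)+\delta)}$ elements. It works for $n_0$ maps close to $f$. Then concatenate.
\end{proof}

\subsection{Recurrence and Pugh's lemma}

\begin{lemma}\label{l.recurrence}
If $\mu$ is ergodic and $h_\mu(f)>0$, then for almost every $x$,
$$\min_{0\le i<j\le n}d(x_i,x_j)\ge e^{-o(n)}.$$
\end{lemma}
\begin{proof}
The first return time of a typical point to its $(l,\rho)$-Bowen ball has exponential growth rate, in $l$, tending to $h_\mu(f)$ as $\rho\to0$ \cite{DW,Va}. So there are $\rho>0$ and a set $G$ of positive measure on which this time exceeds $e^{lh_\mu(f)/2}$ for all $l\ge l_0$.

Suppose that $d(x_i,x_j)\le e^{-\delta n}$, where $x$ is typical and $n$ is large. By the ergodic theorem, $x_{i+s}\in G$ for some $0\le s=o(n)$. As $f$ is Lipschitz, $x_{j+s}$ lies in the $(l,\rho)$-Bowen ball of $x_{i+s}$, with $l$ proportional to $\delta n$. This contradicts $j-i\le n$.
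\end{proof}

\begin{theorem}[Pugh; see {\cite[Th\'eor\`eme A.1]{BC}, \cite[Th\'eor\`eme 2.5]{Cr2}}]\label{t.pugh}
For any $C^1$ neighborhood $\cU$ of $f$ and any $\e>0$, there are $N\ge1$ and a chart around each point of $M$ with the following property. Let $X$ be a cube such that the concentric cube $X'=(1+\e)X$ lies in the chart and is disjoint from its first $N-1$ iterates. For any $x,x'\in X$ there is $g\in\cU$, equal to $f$ outside $\bigcup_{0\le i<N}f^i(X')$, such that $g^N(x')=f^N(x)$.
\end{theorem}

\subsection{Dominated splittings}

Consider a bi-infinite sequence of isomorphisms between Euclidean spaces, bounded together with their inverses. An \emph{$(N,j)$-dominated splitting} is an invariant splitting $E\oplus F$, with $\dim E=j$, such that $\|P|_F\|\le\frac12\bm(P|_E)$ for every product $P$ of at least $N$ consecutive maps. We use the same term for $Df$ over an invariant set. Such a splitting is unique and passes to limits. It persists under small perturbations, with $2N$ in place of $N$.

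We need the cone criterion in the following uniform form.

\begin{lemma}\label{l.cones}
Fix $f,N,j$. There are numbers $\rho,\kappa>0$, a $C^1$ neighborhood $\cN$ of $f$, and an open set $U$ whose closure carries a continuous splitting $\bar E\oplus\bar F$ with $\dim\bar E=j$, continuous norms $|v|=\max(|v_{\bar E}|,|v_{\bar F}|)$ and a continuous function $\vartheta>0$, with the properties below. A vector is called \emph{vertical} if $|v_{\bar F}|\le|v_{\bar E}|$.
\begin{enumerate}
\item If $g\in\cN$ is sufficiently $C^0$ close to $f$, then $U$ contains the $10\rho$-neighborhood of every compact $g$-invariant set with an $(N,j)$-dominated splitting.
\item If $g\in\cN$ and $y,g(y)\in U$, the map $\exp_{g(y)}^{-1}\circ g\circ\exp_y$ extends from the ball of radius $10\rho$ to a diffeomorphism $\hat g_y:T_yM\to T_{g(y)}M$. For $w=v-v'$ and $w'=\hat g_y(v)-\hat g_y(v')$:
\begin{itemize}
\item[--] if $w$ is vertical, then $w'$ is vertical and $|w'|\ge e^\kappa\vartheta(y)|w|$;
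\item[--] if $w'$ is not vertical, then $|w'|\le\vartheta(y)|w|$.
\end{itemize}
\item Let $P$ be the derivative of a composition of $n$ maps of $\cN$ along an orbit in $U$. Its Jacobian on any vertical $j$-plane is uniformly comparable to $\|\wedge^jP\|$. If each factor changes by $o(1)$, these quantities change by a factor $e^{o(n)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda$ be the compact set of points whose $f$-orbit has a $(2N,j)$-dominated splitting. In an adapted metric \cite{Go} one has $\|Df|_F\|<\bm(Df|_E)$ on $\Lambda$. Let $\vartheta$ be the geometric mean of the two sides, and extend all these objects to a small neighborhood $U$ of $\Lambda$.

The inequalities of item 2 are strict for $Df$, so they survive the addition of a term with small Lipschitz constant. After a cutoff, the lifts of the maps of $\cN$ have this form. Item 3 is the usual consequence of the strict invariance of the cones.

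Finally, let $g\in\cN$ tend to $f$ in the $C^0$ topology. The sets in item 1 accumulate on $f$-orbits along which $Df$ is a small perturbation of an $(N,j)$-dominated sequence. These orbits lie in $\Lambda$.
\end{proof}

The \emph{chord} from $y$ to $y'$ is $\exp_y^{-1}(y')$. We take $\rho$ small enough that each disc $\exp_o\{v\in\bar E(o):\|v\|\le\rho\}$ is a graph of slope at most $1/2$ over $\bar E$ in the exponential chart at any of its nearby points of $U$. For a set as in item 1, the bundle $E$ lies uniformly inside the vertical cone and $F$ lies outside it. In particular
\begin{equation}\label{e.theta}
\|Dg^n|_{F(y)}\|\le C\prod_{i<n}\vartheta(y_i).
\end{equation}

\subsection{Perturbations at a small scale}\label{s.noise}

Fix a smooth function $\phi:\mathbb R^d\to[0,1]$, radial, equal to $1$ on $B(0,3)$ and supported in $B(0,4)$. Let $\eta,r>0$ be small. For $z\in M$ and $\theta=(\xi,L)$ in the unit ball of $T_zM\times\operatorname{End}(T_zM)$, define in normal coordinates at $z$
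$$\psi_{z,\theta}(v)=v+\phi(v/r)\big(\eta r\xi+e^{\eta L}v-v\big).$$
On $B(0,3r)$ this is the affine map $\eta r\xi+e^{\eta L}v$.

Take a maximal $r$-separated set $Z\subset M$. For $\omega=(\theta_z)_{z\in Z}$, let $\psi_\omega$ be the composition of the maps $\psi_{z,\theta_z}$ in a fixed order. Near a point $y$, it depends only on the boundedly many $\theta_z$ with $d(z,y)\le5r$. It is $O(\eta r)$-close to the identity in the $C^0$ topology and $O(\eta)$-close in the $C^1$ topology, and its second derivatives are $O(1/r)$. Every point meets the affine part of one of the factors.

\section{Modifying the derivative along an orbit segment}

In Sections 3--5 we fix a reference diffeomorphism $f_0$ and an isometric embedding $M\subset\mathbb R^D$. The \emph{cost} of a linear map $B:T_xM\to\mathbb R^D$ is
$$\cost(B)=\|B-Df_0(x)\|_{HS}^2,$$
where the norm is the Hilbert--Schmidt norm. We set $\cost(f)=\max_x\cost(Df(x))$. All costs will be less than a small fixed $\beta_0$, so our linear maps and their inverses are uniformly bounded. The letters $C,c$ denote positive constants which depend only on $M$ and $f_0$. Other dependences are displayed.

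\subsection{Realizable blocks}

A \emph{block} over an orbit segment $x_0,\dots,x_T$ is a sequence $A$ of isomorphisms $A_i:V_i\to V_{i+1}$, where $V_i=T_{x_i}M$. We write $A^{(i)}=A_{i-1}\cdots A_0$. The block of derivatives of $f$ is denoted by $A(x,T)$.

\begin{definition*}
We write $A\xrightarrow{p,\beta}B$ if there are a bounded convex open set $\Omega\subset V_0$, smooth diffeomorphisms $\psi_i$ of $V_i$ with compact support in $A^{(i)}\Omega$, and an open set $\Omega'\subset\Omega$ with $\vol\Omega'>p\vol\Omega$, such that:
\begin{itemize}
\item[--] $\cost(A_iD\psi_i(v))<\beta$ for all $i$ and $v$;
\item[--] along the orbit of any point of $\Omega'$ under the maps $A_i\circ\psi_i$, the successive derivatives are the $B_i$.
\end{itemize}
\end{definition*}

Any bounded open set can be almost filled by finitely many disjoint homothetic copies of $\Omega$. Hence the choice of $\Omega$ is irrelevant.

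\begin{lemma}\label{l.compose}
\begin{enumerate}
\item If $A\xrightarrow{p,\beta}B$ and $B\xrightarrow{p',\beta}B'$, then $A\xrightarrow{pp',\beta}B'$.
\item Suppose that $\cost(A_i)\le\beta$ for all $i$, and that $B_i=A_iU_i$ with $\|U_i-\Id\|\le\eta$. If $U_i\ne\Id$ for at most $Q$ indices, $Q\ge1$, then $A\xrightarrow{c^Q,\,\beta+C\eta}B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, almost fill $\Omega'$ by small copies of the domain of the second realization. On each copy, the partial compositions of the first realization are affine, with linear parts $B^{(i)}$. So we may insert rescaled copies of the second realization in the successive images.

For item 2, by item 1 it is enough to treat one index $i$. Choose $\Omega$ such that $A^{(i)}\Omega$ is the unit ball, and take $\psi_i(v)=v+\phi(5v)(U_i-\Id)v$.
\end{proof}

A \emph{covector orbit} is a sequence of non-zero $\ell_i\in V_i^*$ with $\ell_{i+1}\circ A_i=\ell_i$. An \emph{$\eta$-chain} is a sequence for which the lines spanned by $\ell_i$ and $\ell_{i+1}\circ A_i$ make an angle at most $\eta$. It has a \emph{jump} at $i$ if these lines differ.

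Given a chain and small numbers $t_i$ which vanish at the jumps, let $U_i$ be the identity on $\ker\ell_i$ and the multiplication by $e^{t_i}$ on its orthogonal line. We call $B=(A_iU_i)$ the block obtained by applying the \emph{rates} $t_i$ along the chain.

\begin{lemma}\label{l.rates}
Suppose that the $\eta$-chain has at most $Q$ jumps, and that all $A_i$ and $B_i$ have cost at most $\beta$. Then $A\xrightarrow{p,\,\beta+C\eta}B$, with
$$p=c(\eta,Q)\exp\Big(-\max_{0\le n\le T}\sum_{i<n}t_i\Big).$$
\end{lemma}
\begin{proof}
Assume first that $\ell$ is an orbit. Choose diffeomorphisms $\varphi_i$ of $\mathbb R$, supported in $(-1,1)$, such that $\varphi_i(s)=e^{t_i}s$ for $|s|\le c\eta$ and such that $\varphi_i'$ stays within $\eta$ of the interval with endpoints $1$ and $e^{t_i}$.

Let $n_i$ be normal to $\ker\ell_i$, with $\ell_i(n_i)=1$. Let $\pi_i$ be $(A^{(i)})^{-1}$ followed by the orthogonal projection onto $\ker\ell_0$. For $R$ large, set $\Omega=\{|\ell_0|<1,\ \|\pi_0\|<5R\}$ and
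$$\psi_i(v)=v+\phi(\pi_iv/R)\big(\varphi_i(\ell_iv)-\ell_iv\big)n_i .$$
The displacements are bounded independently of $R$. So, for $R$ large, $D\psi_i$ is within $2\eta$ of the segment $[\Id,U_i]$. The bound on the cost follows by convexity. The set $\Omega'$ defined by $\|\pi_0\|<R$ and $|\ell_0|<c\eta\exp(-\max_n\sum_{i<n}t_i)$ has the required properties.

In general, first insert rotations of angle at most $\eta$ at the jumps, so that the chain becomes an orbit up to scalars. Then apply the rates, and finally remove the rotations. By Lemma~\ref{l.compose}, the first and last operations multiply $p$ by a constant depending only on $Q$.
\end{proof}

Let $E\subset V_0$ have dimension $j$ and $F\subset V_T$ codimension $j$. We call $(E,F)$ a \emph{pair of index $j$}, and denote by $E_i,F_i\subset V_i$ its transports by $A$. Put
$$J(A;E,F)=\big|\det\big(A^{(T)}:E\to V_T/F\big)\big|\le\|\wedge^jA^{(T)}\|.$$
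Suppose that there is $i_0$ such that, whenever $t_i\neq0$, the covector $\ell_i$ vanishes on $E_i$ if $i<i_0$, and on $F_i$ if $i\ge i_0$. Before $i_0$, the maps $U_i$ fix $E_i$ pointwise. From $i_0$ on, they fix $F_i$ pointwise and have determinant $e^{t_i}$ on $V_i/F_i$. Therefore
\begin{equation}\label{e.J}
J(B;E,F)=J(A;E,F)\exp\Big(\sum_{i\ge i_0}t_i\Big).
\end{equation}

\subsection{Exchanges}

A segment $[i_0,i_1]$ of a sequence of isomorphisms is an \emph{$(\eta,j)$-exchange} if the following holds. For every $j$-plane $E\subset V_{i_0}$ and every plane $F\subset V_{i_1}$ of codimension $j$, there is an $\eta$-chain on the segment whose first covector vanishes on $E$ and whose last covector vanishes on $F$.

\begin{lemma}\label{l.exchange}
For each $\eta>0$ there is $N(\eta)$ such that any bi-infinite sequence (with our uniform bounds) which contains no $(\eta,j)$-exchange has an $(N(\eta),j)$-dominated splitting.
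\end{lemma}
\begin{proof}
Take a segment and planes $E,F$ for which there is no such chain. Transport them along the segment, and let $E^0,F^0$ be their annihilators. Before the last time, the angle between $E^0$ and $F^0$ exceeds $\eta$, since otherwise one jump would suffice. In particular $E$ and $F$ are complementary.

Let $\alpha,\alpha'$ be covector orbits in $E^0,F^0$, of norm one at a time $i$. Consider chains of the form $\alpha_l+s_l\alpha'_l$, and the ratio $w=\|s_l\alpha'_l\|/\|\alpha_l\|$. Put $\zeta=c\eta^2$. One jump can change $w$ from $0$ to $\zeta$, or multiply it by $1+\zeta$. If $w\ge1/\zeta$, one jump reaches $F^0$. Hence, for $l>i$ before the last time,
$$\zeta(1+\zeta)^{l-i-1}\,\|\alpha'_l\|/\|\alpha_l\|<1/\zeta.$$
By duality and the bound on the angle, the product $P$ from $i$ to $l$ satisfies $\|P|_F\|\le C(\eta)(1+\zeta)^{-(l-i)}\bm(P|_E)$. We conclude by taking a limit over larger and larger segments.
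\end{proof}

Suppose that $\mu$ is ergodic and that $\supp\mu$ has no $(N(\eta),j)$-dominated splitting. Then, for some $Q$, the set of $x$ such that $A(x,Q)$ is an $(\eta,j)$-exchange has positive measure. By the ergodic theorem, \emph{for almost every $x$, every time in $[0,T]$ is within $o(T)$ of an $(\eta,j)$-exchange of length $Q$ contained in $A(x,T)$}.

\section{A sufficient condition for large entropy}

In this section we turn modifications of blocks into entropy. For $\cost(f)<\beta$, put
$$v_j^\beta(x,T)=\sup\big\{\log\big(p\|\wedge^jB^{(T)}\|\big):\ A(x,T)\xrightarrow{p,\beta}B\big\}.$$
Then $\log\|\wedge^jDf^T(x)\|\le v_j^\beta(x,T)\le CT$. The maps $\psi_i$ of a realization at $x$ also give a realization at all nearby points, with the same matrices $A_i^{-1}B_i$ in local trivializations. So $v_j^\beta(\cdot,T)$ is lower semi-continuous.

\begin{theorem}\label{t.realize}
Let $\cost(f)<\beta$, let $\mu$ be an ergodic measure of $f$ with positive entropy, and let $0\le j\le d$. Put
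$$\Gamma=\limsup_{T\to\infty}\frac1T\int v_j^\beta(x,T)\,d\mu-\lambda^+(\mu).$$
For every $\e>0$ there is a diffeomorphism $g$ with
$$d_{C^0}(f,g)<\e,\qquad \cost(g)<\beta+\e,\qquad h_*(g)>h_\mu(f)+\Gamma-\e.$$
\end{theorem}

The idea is a count of volumes. About $e^{nh_\mu(f)}$ typical orbit segments can be closed by one perturbation. Each is followed by a set of volume $e^{-n\lambda^+(\mu)}$, and a proportion $p$ of this set sees the modified derivative in each block. A Bowen ball of such a point has volume about $\prod\|\wedge^jB^{(T)}\|^{-1}$. A random perturbation makes these proportions multiply, and Lemma~\ref{l.recurrence} provides the necessary independence.

\begin{proof}
Let $\eta$ be small and $\kappa=\eta^2/(60d)$. We take $T$ large, with
$$\frac1T\int u\,d\mu\ge\Gamma-\eta,\qquad\text{where }u(x)=v_j^\beta(x,T)-\log\|\wedge Df^T(x)\|.$$
Constants $C_\eta,c_\eta$ depend on $\eta$ but not on $T$. We may assume that each term $C_\eta/T$ below is less than $\kappa$.

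\medskip
\noindent\emph{Step 1: a tower.}
Take a Rokhlin tower of height $T$ and measure greater than $1-1/T$. Replacing its base by one of its levels, we get a base $\Delta$ with $\int_\Delta u\,d\mu\ge\Gamma-2\eta$. For $x\in\Delta$, choose measurably a realization $A(x,T)\xrightarrow{p(x),\beta}B(x)$ which attains $v_j^\beta$ up to an error $1$. Set
$$a_l=\int_\Delta\log\|\wedge^lB(x)^{(T)}\|\,d\mu,\qquad b=\int_\Delta\big(\log\|\wedge Df^T\|-\log p\big)\,d\mu .$$
The sequence $a_l$ is concave.

Multiply the first $s\le\eta T$ maps of every $B(x)$ by $e^{-\eta}$. By Lemma~\ref{l.compose}, this increases $\beta$ and $b$ by at most $C\eta$. It subtracts $\eta s\mu(\Delta)$ from each slope $a_l-a_{l-1}$. We can choose $s$ so that all slopes have modulus greater than $3\kappa$. If $k$ maximizes the new sequence $a_l$, then
\begin{equation}\label{e.gap}
a_{k\pm1}<a_k-3\kappa,\qquad a_k-b>\Gamma-C\eta.
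\end{equation}
(An index outside $[0,d]$ is ignored.) After discarding a set of very small measure, $\Delta$ is a finite union of disjoint compact sets, on each of which the same maps $\psi_i$ are used, with $\Omega$ the unit ball.

\medskip
\noindent\emph{Step 2: closing many orbits at once.}
Take a compact set $G$ as in Lemma~\ref{l.BK}, with $\delta=\eta$. We require that Lemma~\ref{l.recurrence} hold uniformly on $G$. We also require uniform convergence on $G$ of the Birkhoff averages of $\mathbf 1_\Delta$ and of the integrands above, extended by zero.

Choose $\e'$ with $(1+2\e')^{d+1}<5/4$, and apply Theorem~\ref{t.pugh} to $\e'$ and the $\eta$-neighborhood of $f$. Consider cubes $X\subset X'=(1+\e')X\subset X''=(1+2\e')X$ centered at a typical point of $G$. As they shrink, the proportion of $\mu(X)$ carried by $G$ tends to $1$, and $\mu(X)$ stays above a constant times the $d$-th power of the size. So there are arbitrarily small cubes with $\mu(G\cap X)\ge\frac34\mu(X'')$.

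The first return map to $X''$ preserves $\mu$. Hence the points of $G\cap X$ whose first return to $X''$ lies in $X$ have measure at least $\mu(X'')/2$. For some $n$, those with return time $n$ form a set $Y$ with $\mu(Y)\ge\mu(X'')/(4n^2)$. As the cubes shrink, $n$ tends to infinity. By Lemma~\ref{l.recurrence}, the size of $X$ is at least $e^{-o(n)}$, and so is $\mu(Y)$.

Choose $r\to0$, with $r\ge e^{-o(n)}$, smaller than the fourth power of the size of $X$ and of the minimum in Lemma~\ref{l.recurrence}. By the pigeonhole principle, we may assume that $Y$ and $f^n(Y)$ have diameter at most $r^2$. Fix $x^*\in Y$. Let $f_1$ be given by Theorem~\ref{t.pugh}, with $f_1^N(x^*_n)=x^*_N$. To each $x\in Y$ we associate the points
$$z_i=f_1^i(x_n^*)\ \ (0\le i<N),\qquad z_i=x_i\ \ (N\le i<n),\qquad z_n=z_0.$$
They form a pseudo-orbit of $f_1$ with errors $O(r^2)$. For $i<N$ one has $z_i\in f^i(X')$, whereas the later points avoid the sets $f^i(X'')$, $i<N$. Thus $z_0,\dots,z_{n-1}$ are at mutual distance greater than $\sqrt r$, and $f_1=f$ on $B(z_i,\sqrt r)$ for $N\le i<n$.

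By Lemma~\ref{l.BK}, $Y$ contains an $(n,\rho)$-separated set $Y_0$ with at least $e^{n(h_\mu(f)-\eta)-o(n)}$ points. They are necessarily separated at times in $[N,n)$.

\medskip
\noindent\emph{Step 3: a random perturbation.}
Take a maximal family of disjoint balls $B(z,r^2)$ centered in the $\sqrt r$-neighborhood of $\Delta$. For each of them, rescale the corresponding maps $\psi_i$ by $r^2$ and place them in normal coordinates at $f^i(z)$. For $r$ small, their supports lie in the pairwise disjoint sets $f^i(B(z,r^2))$, $0\le i<T$. They define a smooth diffeomorphism $\Psi$.

Let $f_2$ be a mollification of $f_1$ at scale $r^3$, and let $\tilde f=f_2\circ\Psi$. Consider a ball $B(z,r^2)$ along whose tower $f_1=f$. After rescaling, $\tilde f$ converges in the $C^1$ topology to the model maps $A_i\circ\psi_i$. So a proportion at least $p$ of the points of the ball \emph{follow $B$}, meaning that their next $T$ derivatives are $o(1)$-close to the $B_i$.

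Let $g_\omega=\psi_\omega\circ\tilde f$, with $\psi_\omega$ as in Section~\ref{s.noise}. The $\theta_z$ are independent. Each equals $0$ with probability $1-\eta$, and is uniformly distributed otherwise. The second derivatives of $g_\omega$ are $O(r^{-3})$.

Fix $x\in Y_0$ and put $r_1=c\eta r$. Start from a point $y_0\in B(z_0,r_1)$ and a $k$-plane $E_0$, constant in a chart. We follow their images $y_i,E_i$, and keep $y_i$ at distance $O(r)$ from $z_i$. Since the $z_i$ are far apart, each step involves coordinates of $\omega$ that have not been seen before.

Call $[i,i+T]$ a \emph{passage} if $z_i\in\Delta$ and $N\le i\le n-T$. The first $T-1$ steps of a passage are \emph{quiet}, and all other steps are \emph{steered}.
\begin{itemize}
\item At a quiet step we require that the relevant $\theta_z$ vanish. This has probability at least $e^{-C\eta}$.
\item At a steered step, $\tilde f(y_l)$ will be within $Cr_1$ of $z_{l+1}$. With probability at least $c_\eta$, the only relevant non-zero coordinate is that of the nearest point of $Z$. Its component $L$ can make $E_{l+1}$ transverse, with angle at least $c_\eta$, to any prescribed plane of codimension $k$. Its component $\xi$ translates the point. So the conditional law of $y_{l+1}$, restricted to this transversality event, dominates $c_\eta$ times the normalized volume of $B(z_{l+1},r_1)$. We require that $y_{l+1}$ lie in this ball.
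\item At the steered step which leads into a passage $[i,i+T]$, the prescribed plane is spanned by the $d-k$ least expanded singular directions of $B(z_i)^{(T)}$. We also require that $y_i$ follow $B$ and lie in the convex set $\{\|v\|\le r_1,\ \|Df^T(z_i)v\|\le r_1\}$. This set contains a ball of radius much larger than $r^2$. So these points occupy a proportion at least $c\,p(z_i)/\|\wedge Df^T(z_i)\|$ of $B(z_i,r_1)$.
\end{itemize}
The last requirement ensures that the passage ends within $2r_1$ of $z_{i+T}$, before its steered step.

Call $y_0$ \emph{successful} if all the requirements hold. There are at most $3n/T+o(n)$ steered steps. So the probability of success is at least $e^{-n(b+C\eta)-o(n)}$. The events corresponding to distinct $x\in Y_0$ are disjoint. Hence we can fix $\omega$ for which the set $\Sigma$ of successful points satisfies
\begin{equation}\label{e.volume}
\vol\Sigma\ge e^{n(h_\mu(f)-b-C\eta)-o(n)}.
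\end{equation}

\medskip
\noindent\emph{Step 4: the successful orbits are hyperbolic.}
Let $P=P_{i,i'}$ be the derivative from time $i$ to time $i'$ along a successful orbit. In a passage, the Jacobian on the transported plane is at least $c_\eta\|\wedge^kB^{(T)}\|$. Each steered step contributes a bounded factor. The uniform Birkhoff estimates give
$$\log\|\wedge^lP\|\le(i'-i)(a_l+\kappa)+o(n),\qquad\log\Jac(P|_{E_i})\ge(i'-i)(a_k-\kappa)-o(n).$$
The conorm of $P|_{E_i}$ is at least $\Jac(P|_{E_i})/\|\wedge^{k-1}P\|$. The norm of the map induced on the quotient by $E_i$ is at most $\|\wedge^{k+1}P\|/\Jac(P|_{E_i})$. By \eqref{e.gap}, the first is at least $e^{\kappa(i'-i)-o(n)}$ and the second is at most $e^{-\kappa(i'-i)+o(n)}$.

Let $F_i$ be the pull-back of $E_n^\perp$. Writing the cocycle in triangular form and summing a geometric series, we see that $F_i$ is the graph of a map $E_i^\perp\to E_i$ of norm at most $e^{o(n)}$. Let $\pi_E,\pi_F$ be the projections of this splitting. There is then $R=e^{o(n)}$, larger than $n$ and $r^{-4}$, such that
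\begin{equation}\label{e.dichotomy}
\|P\pi_F\|,\ \|P^{-1}\pi_E\|\le Re^{-\kappa(i'-i)},\qquad\|\wedge^kP\|\le R\Jac(P|_{E_i}).
\end{equation}

Consider the $(n,R^{-10})$-Bowen ball of a successful point, in exponential charts along its orbit. The derivatives there, and their averages along segments, are within $R^{-9}$ of those on the orbit. Let $P'$ be a product of $n$ such matrices. Expanding the product and using \eqref{e.dichotomy},
$$\|\wedge^kP'-\wedge^kP_{0,n}\|\le R\big((1+CR^{-8})^n-1\big)\Jac(P_{0,n}|_{E_0})\le\tfrac12\Jac(P_{0,n}|_{E_0}).$$
So, on each slice of the Bowen ball parallel to $E_0$, the map $g_\omega^n$ followed by the orthogonal projection onto $E_n$ is injective, with Jacobian at least $\frac12\Jac(P_{0,n}|_{E_0})$. The Bowen ball therefore has volume at most $e^{-n(a_k-\kappa)+o(n)}$.

By \eqref{e.volume} and \eqref{e.gap}, $\Sigma$ contains an $(n,R^{-10})$-separated set $S$ with
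$$\#S\ge e^{n(h_\mu(f)+\Gamma-C\eta)-o(n)}.$$
By the pigeonhole principle, we may assume that $y_0,y_n,E_n,F_0$ vary by less than $R^{-20}$ over $S$.

\medskip
\noindent\emph{Step 5: concatenation.}
Choose a map $\psi_{z_0,\theta}$ which, for one orbit of $S$, sends $y_n$ to $y_0$ and sends $E_n$ to a plane making an angle at least $c_\eta$ with $F_0$. Let $g=\psi_{z_0,\theta}\circ g_\omega$. The points $y_1,\dots,y_{n-1}$ avoid the support of $\psi_{z_0,\theta}$. So any finite concatenation of orbit segments from $S$ is a pseudo-orbit of $g$ with errors $O(R^{-20})$.

Let $g'$ be $R^{-20}$-close to $g$ in the $C^0$ topology. In charts along this pseudo-orbit, the orbits of $g'$ are the solutions of
$$v_{i+1}=D_iv_i+e_i(v_i),$$
where $D_i$ is the derivative of $g$, $e_i$ is continuous, and $\|e_i(v)\|\le R\|v\|^2+CR^{-20}$.

The linear equation has a solution operator of norm at most $R^4$, for the supremum norm. Indeed, on each segment, \eqref{e.dichotomy} gives a solution operator of norm at most $nR$. At a junction, decompose the mismatch along the incoming plane $E$ and the outgoing plane $F$, which are transverse. Remove it by propagating the first component backward and the second forward. This creates new mismatches smaller by a factor $C_\eta Re^{-\kappa n}$, so the procedure converges.

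Brouwer's theorem now gives an orbit of $g'$ with $\|v_i\|\le R^{-11}$ for all $i$. Distinct concatenations give separated orbits. Hence $h_*(g)\ge\frac1n\log\#S$. By construction, $d_{C^0}(f,g)\le C\eta$ and $\cost(g)\le\beta+C\eta$. It remains to take $\eta$ small and $n$ large.
\end{proof}

Taking $f_0=f$, $\beta$ small and $B=A$, and using the variational principle, we get the following.

\begin{corollary}\label{c.usc}
For every $f$, one has $h_{top}(f)\le\limsup_{g\to f}h_*(g)$, the limit being taken in the $C^1$ topology.
\end{corollary}

\section{Weak exponents without domination}

A \emph{$\chi$-weak measure} is an ergodic measure $\mu$ with $h_\mu(f)>d\chi$, together with a chosen exponent $\lambda\in[-\chi,\chi]$. Let $E^c$ be the Oseledets bundle of $\lambda$. Let $E^u$ and $E^s$ be the sums of the bundles with larger and smaller exponents. They are non-trivial by Ruelle's inequality. We write $k=\dim E^u$.

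\begin{definition*}
The weak measure is \emph{$N$-free} if $\dim E^c\ge2$, or if $\supp\mu$ has neither an $(N,k)$- nor an $(N,k+1)$-dominated splitting. It is \emph{$N$-dominated} if $\dim E^c=1$ and $\supp\mu$ has both splittings.
\end{definition*}

When $\dim E^c\ge2$, there is no dominated splitting of index $k+1$, since two equal exponents cannot be separated.

We work with $A=A(x,T)$, for $x$ typical and $T$ large. By Oseledets' theorem, the angles between the Oseledets bundles are at least $e^{-o(T)}$ along the block. On any subinterval of length $l$, every vector of a bundle with exponent $\lambda'$ is multiplied by $e^{l\lambda'+o(T)}$.

Call a pair \emph{good} if
\begin{equation}\label{e.good}
J(A;E,F)\ge e^{T(\lambda^+(\mu)-d\chi)-o(T)}.
\end{equation}
The pair $(E^u,E^c\oplus E^s)$, of index $k$, is good. So is the pair $(E^u\oplus e,\ e'\oplus E^s)$, of index $k+1$, where $e$ is a line and $e'$ a hyperplane of $E^c$ which are orthogonal at time $0$ or at time $T$.

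\begin{proposition}\label{p.gain}
For every small $t>0$ there is $N$ with the following property. Let $\cost(f)\le t^2$, and let $\mu$ be $\chi$-weak. Suppose that $\supp\mu$ has no $(N,j)$-dominated splitting for some $j\in\{k,k+1\}$. Then there are diffeomorphisms $g$, arbitrarily $C^0$ close to $f$, with
$$\cost(g)\le Ct^2,\qquad h_*(g)>h_\mu(f)+t/4-d\chi.$$
\end{proposition}
\begin{proof}
Let $\eta=t^2$ and $N=N(\eta)$. Take a good pair of index $j$ and an $(\eta,j)$-exchange near the time $T/2$. We get a chain with at most $Q$ jumps, which vanishes on $E_i$ before the exchange and on $F_i$ after it.

Apply the rate $-t$ at $\lfloor T/3\rfloor$ times before the exchange, and the rate $t$ at as many times after it. The partial sums of the rates are non-positive, so Lemma~\ref{l.rates} gives a constant $p$. By \eqref{e.J}, $J$ is multiplied by $e^{t\lfloor T/3\rfloor}$. Fatou's lemma gives $\Gamma\ge t/3-d\chi$, and Theorem~\ref{t.realize} applies.
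\end{proof}

The next proposition is the central point of the paper. For a free measure, the gain of entropy is much larger than the increase of the cost, \emph{whatever the cost already spent}. The reason is that the center direction can be expanded or contracted without loss of entropy. We use this freedom to lower the cost at many times, and then spend what has been saved.

\begin{proposition}\label{p.kink}
For every small $\tau>0$ there is $N$ with the following property. Let $\cost(f)\le\beta\le\beta_0/2$, and let $\mu$ be $\chi$-weak and $N$-free. Then there are diffeomorphisms $g$, arbitrarily $C^0$ close to $f$, with
$$\cost(g)\le\beta+3\tau^9,\qquad h_*(g)>h_\mu(f)+\tau^8/200-d\chi .$$
\end{proposition}
\begin{proof}
Let $\eta=\tau^{10}$, $N=N(\eta)$ and $\beta'=\beta+2\tau^9$. We will show that for typical $x$ and large $T$ there is $j\in\{k,k+1\}$ such that
\begin{equation}\label{e.goal}
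v_j^{\beta'}(x,T)\ge T\big(\lambda^+(\mu)-d\chi+\tau^8/50\big)-o(T).
\end{equation}
For the other index, the same bound holds without the term $\tau^8/50$, by \eqref{e.good}. Adding the two bounds and using Fatou's lemma, we get $\Gamma\ge\tau^8/100-d\chi$ for one of the two indices. Theorem~\ref{t.realize} then concludes.

For a covector $\ell$ at time $i$, let $n$ be a unit normal to its kernel, and put
$$\sigma_i(\ell)=2\big\langle(A_i-Df_0(x_i))n,\ A_in\big\rangle.$$
Applying the rate $t_i$ along $\ell$ changes the cost by
\begin{equation}\label{e.cost}
t_i\sigma_i(\ell)+O(t_i^2),\qquad\text{and }|\sigma_i|\le C.
\end{equation}
We say that $i$ is a \emph{cheap time} of a block $B$ if $\cost(B_i)\le\beta-\tau^7/2$. Below, numbers of times are rounded to integers.

\begin{claim}\label{c.slack}
Suppose that $A\xrightarrow{p,\,\beta+\tau^9+C\eta}B$, and that $pJ(B;E,F)$ satisfies the lower bound in \eqref{e.good} for a pair of index $j$. Suppose also that $B=A$ on an $(\eta,j)$-exchange of bounded length which has at least $T/50$ cheap times on each side. Then \eqref{e.goal} holds.
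\end{claim}
\begin{proof}
Argue as in Proposition~\ref{p.gain} for the block $B$. Use the rate $-\tau^8$ at $T/50$ cheap times before the exchange, and the rate $\tau^8$ at $T/50$ cheap times after it. The cost at these times stays below $\beta$. Compose the two realizations by Lemma~\ref{l.compose}.
\end{proof}

Let $\cL^u,\cL^c,\cL^s$ be the splitting of the cotangent space dual to $E^u\oplus E^c\oplus E^s$. For instance, $\cL^c$ consists of the covectors which vanish on $E^u\oplus E^s$.

\medskip
\noindent\emph{Case 1: some orbit $\ell$ in $\cL^c$ has $|\sigma_i(\ell_i)|>\tau^3$ for at least $T/10$ times.}
One sign occurs for at least $T/20$ of these times. At these times we apply along $\ell$ the rate $\pm\tau^4$ of the opposite sign. By \eqref{e.cost}, they become cheap. We choose a good pair as follows.
\begin{itemize}
\item If the rates are positive, take $j=k+1$ and $F=(E^c\cap\ker\ell)\oplus E^s$. By \eqref{e.J}, $J$ is multiplied by $\exp(\sum t_i)$. By Lemma~\ref{l.rates}, $p$ is a constant times $\exp(-\sum t_i)$.
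\item If the rates are negative, take $E\subset\ker\ell$. We use $j=k$ if $\dim E^c=1$, and $j=k+1$ otherwise. Then $J$ is unchanged and $p$ is constant.
\end{itemize}
In both cases $\supp\mu$ has no $(N,j)$-dominated splitting, because $\mu$ is free. Choose an $(\eta,j)$-exchange within $o(T)$ of the median of our times, and set the rates equal to zero on it. Claim~\ref{c.slack} applies.

\medskip
From now on, every orbit in $\cL^c$ satisfies $|\sigma_i|\le\tau^3$ except at fewer than $T/10$ times.

\medskip
\noindent\emph{Case 2: $\dim E^c\ge2$.}
The cocycle induced on $TM/(E^u\oplus E^s)$ is bounded, together with its inverse, and has a single exponent. So it has no dominated splitting. By Lemma~\ref{l.exchange} and the ergodic theorem, it has an $(\eta,1)$-exchange of bounded length near $T/2$.

The dual of this quotient is $\cL^c$. For a good pair of index $k+1$, we thus get a chain in $\cL^c$ which vanishes on $E_i$ before the exchange and on $F_i$ after it. Apply the rates $-\tau^8$ and $\tau^8$ on the two sides, each at $T/50$ times where $|\sigma_i|\le\tau^3$. The cost increases by $O(\tau^{11})$. Lemma~\ref{l.rates} and \eqref{e.J} give \eqref{e.goal}.

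\medskip
\noindent\emph{Case 3: $\dim E^c=1$.}
Let $\ell^c$ be an orbit in $\cL^c$. Take an $(\eta,k+1)$-exchange near $2T/3$, and apply it to the good pair $(E^u\oplus E^c,E^s)$. We get a chain which is an orbit $\ell^s$ in $\cL^s$ before the exchange, and an orbit $\ell'$ in $\cL^c\oplus\cL^u$ after it.

Covector orbits in $\cL^s$ grow exponentially faster than those in $\cL^c$, which grow exponentially faster than those in $\cL^u$. Hence an $\eta$-chain can pass from $\ell^c$ to $\ell^s$, or from $\ell'$ to $\ell^c$, in $o(T)$ steps and with two jumps. The first jump adds a small multiple of the target. The second is made when this component has become dominant. There are two possibilities.

\smallskip
(a) \emph{One has $\sigma_i(\ell_i^s)\ge-\tau$ for at least $T/7$ times in the middle third of $[0,T]$.} Use the chain which follows $\ell^s$, crosses the exchange, and then passes from $\ell'$ to $\ell^c$. Apply the rate $-\tau^8$ at $T/50$ of these times, before the exchange. Apply the rate $\tau^8$ at $T/50$ later times at which the chain is $\ell^c$ and $|\sigma_i|\le\tau^3$. The cost increases by at most $\tau^9+O(\tau^{16})$, and $p$ is constant. Since $\ell^c$ vanishes on $E^s$, formula \eqref{e.J} gives \eqref{e.goal}.

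\smallskip
(b) \emph{Otherwise, $\sigma_i(\ell_i^s)<-\tau$ for at least $T/7$ times in the middle third.} Use the chain which follows $\ell^c$ during the first third and then passes to $\ell^s$. Apply the rate $-\tau^6$ at $T/20$ times of the first third where $|\sigma_i(\ell^c_i)|\le\tau^3$. Apply the rate $\tau^6$ at $T/20$ later times at which the chain is $\ell^s$ and $\sigma_i<-\tau$.

The cost increases by at most $\tau^9+O(\tau^{12})$ at the first times, and the later times become cheap. The partial sums of the rates are non-positive, so $p$ is constant. Both covectors vanish on $E^u$, so $J$ is unchanged for the pair $(E^u,E^c\oplus E^s)$. Set the rates equal to zero on an $(\eta,k)$-exchange near the median of the cheap times. Claim~\ref{c.slack} applies.
\end{proof}

\begin{corollary}\label{c.free}
Let $\cU$ be a non-empty open subset of $\diff^1(M)$. There are a non-empty open set $\cU_1\subset\cU$, constants $N_1,\chi_1>0$ and a number $h_1<\inf_{\cU_1}h_*$ such that every $\chi_1$-weak $N_1$-free measure of a map of $\cU_1$ has entropy at most $h_1$.
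\end{corollary}
\begin{proof}
Suppose not. Since $h_*$ is lower semi-continuous, the following then holds for every $f\in\cU$ and all $N,\chi,\delta>0$: arbitrarily close to $f$, there is a map having a $\chi$-weak $N$-free measure of entropy greater than $h_*(f)-\delta$.

Take $f_0\in\cU$ as the reference map, and $\tau$ small. By Proposition~\ref{p.kink}, as long as $f_l\in\cU$ we can find $f_{l+1}$, arbitrarily $C^0$ close to $f_l$, with
$$\cost(f_{l+1})\le4(l+1)\tau^9,\qquad h_*(f_{l+1})\ge h_*(f_l)+\tau^8/300 .$$
The entropy is bounded near $f_0$, and this bound is exceeded after $C\tau^{-8}$ steps. But during these steps the cost is $O(\tau)$. So all the maps $f_l$ remain in $\cU$ when $\tau$ is small, a contradiction.
\end{proof}

\section{Weak exponents with domination}

This section has two parts. In the first, we show that $C^0$ small perturbations cannot raise the entropy of weak measures which are dominated on one side. In the second, we lower the entropy of those which are dominated on both sides. We fix $f$ and $N$, write $h=h_{top}(f)$, and take $\rho,\kappa,\cN$ from Lemma~\ref{l.cones}, common to all indices.

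\subsection{Domination on one side}

\begin{lemma}\label{l.family}
There is $C_0$ with the following property. Let $g\in\cN$ be $C^0$ close to $f$, and let $\mu$ be ergodic. Suppose that $\supp\mu$ has an $(N,j)$-dominated splitting $E\oplus F$, and that the largest exponent along $F$ lies in $[-\chi,\chi]$, where $\chi>0$ is small.

Then, for all large $L$, any given subset of $\supp\mu$ of positive measure contains an $(L,\rho)$-separated set $S$ such that:
\begin{itemize}
\item[--] $\#S\ge e^{L(h_\mu(g)-C_0\chi)}$, and $S$ has diameter at most $e^{-\chi L}$;
\item[--] if $y,y'\in S$ stay $\rho$-close up to a time $i\le L$, then either $d(y_i,y'_i)\le e^{-\chi L}$ or the chord from $y_i$ to $y_i'$ is vertical.
\end{itemize}
\end{lemma}
\begin{proof}
A non-vertical vector has norm comparable to that of its $F$-component. So there is $C$, independent of $T$, with the following property. If a chord $w_l$ at $y_l\in\supp\mu$ is short enough and its $T$-th image $w_{l+T}$ is not vertical, then
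\begin{equation}\label{e.chord}
|w_{l+T}|\le C\|Dg^T|_{F(y_l)}\|\,|w_l|.
\end{equation}
Fix $T$ with $\int\log(C\|Dg^T|_F\|)\,d\mu<2\chi T$. Restrict to a set where the Birkhoff averages of this function and of $\log\vartheta$ converge uniformly.

By Lemma~\ref{l.BK} and the pigeonhole principle, this set contains a $(\lfloor(1-\chi)L\rfloor,\rho')$-separated set $S$, of diameter at most $e^{-4\chi L}$ and with the required cardinality. Here $\rho'>0$ is independent of $L$.

Let $y,y'\in S$ stay $\rho$-close up to time $i$. If their chord is not vertical at time $i$, it was not vertical earlier. Sum the logarithms of \eqref{e.chord} over $l$. By induction on the time, the chord has length at most $e^{-4\chi L+2\chi L+o(L)}\le e^{-\chi L}$. This proves the second item.

Finally, suppose that two distinct points of $S$ stay $\rho$-close up to time $L$. Their chord has length at least $\rho'$ at some time before $(1-\chi)L$, and so it is vertical then. By \eqref{e.theta}, $\int\log\vartheta\,d\mu\ge-\chi$. By Lemma~\ref{l.cones}, the chord then grows by a factor at least $e^{(\kappa-\chi)\chi L-o(L)}$, which is impossible.
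\end{proof}

\begin{proposition}\label{p.edge}
There is a $C^1$ neighborhood $\cN'$ of $f$ with the following property. For every $\delta>0$ there is $\chi>0$ such that, if $g\in\cN'$ is sufficiently $C^0$ close to $f$, every $\chi$-weak measure of $g$ which is not $N$-free has entropy at most $h+\delta$.
\end{proposition}
\begin{proof}
If the support has an $(N,k)$-dominated splitting, combine Lemmas~\ref{l.family} and~\ref{l.cover}. If it has an $(N,k+1)$-dominated splitting, do the same for the inverse maps.
\end{proof}

\subsection{Domination on both sides}

\begin{proposition}\label{p.rigid}
Assume that $h>0$, and let $\cU$ be a $C^1$ neighborhood of $f$. There is $\gamma_0>0$ for which one can find $g\in\cU$, arbitrarily $C^0$ close to $f$, with the following property. For every $g'$ sufficiently $C^1$ close to $g$, every $\gamma_0$-weak $N$-dominated measure of $g'$ has entropy at most $h-\gamma_0$.
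\end{proposition}

Here is the idea. Volumes of dimensions $k$ and $k+1$ both grow at rate at most $h$. A vanishing center exponent makes the two Jacobians equal. A random perturbation makes their ratio fluctuate, so that their geometric mean grows at a smaller rate. To pass from this average to all the measures of one diffeomorphism, we estimate a high moment, over orbits which meet different random parameters.

Let $g_\omega=f\circ\psi_\omega$, where $\eta$ is fixed so that these maps lie well inside $\cU\cap\cN$. The $\theta_z$ are now independent with density $\zeta^2$, where $\zeta\ge0$ is a smooth radial function supported in the ball of radius $1/2$. We treat all the indices $k$ simultaneously. For a given $k$, let $U$ be the intersection of the sets given by Lemma~\ref{l.cones} for the indices $k$ and $k+1$. Vertical vectors and $\vartheta$ refer to the index $k$.

Constants may now depend on $f,N,\eta$. They depend neither on $r$ nor, unless indicated, on the small number $\delta$ of Lemma~\ref{l.cover}. The scale $r$ is chosen last.

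For a composition $H$ of $n$ maps, set
$$W(H,y)=\big(\|\wedge^kDH(y)\|\,\|\wedge^{k+1}DH(y)\|\big)^{1/2}$$
if the corresponding orbit of $y$ stays in $U$, and $W(H,y)=0$ otherwise.

\begin{lemma}\label{l.convex}
There is $\gamma>0$ such that, for $\delta>0$ and $r$ small, if $\omega_0,\dots,\omega_{n-1}$ are independent and $H=g_{\omega_{n-1}}\circ\dots\circ g_{\omega_0}$, then
$$\EE\,W(H,y)\le C_\delta r^{-d}e^{n(h+\delta-\gamma)}\qquad\text{for every }y.$$
\end{lemma}
\begin{proof}
Let $\tau$ be small, and let $\tilde p=\zeta^2+C\tau^2$ on the unit ball. Write $\hat\EE$ for the expectation when the coordinates are independent with density proportional to $\tilde p$.

Let $u,u'\ge0$ be functions of the $1$-jet of $\psi_\omega$ at $y$. Assume that they are homogeneous in the derivative, of degrees $k$ and $k+1$. We claim that
\begin{equation}\label{e.onestep}
\EE\sqrt{uu'}\le e^{-\gamma}\sqrt{\hat\EE u\;\hat\EE u'}.
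\end{equation}
Take $z\in Z$ within $r$ of $y$, and fix all the coordinates except $\theta=\theta_z$. Let $v$ be the point to which $\psi_{z,\theta}$ is applied, so that $\|v\|\le2r$. Define
$$T_\pm(\xi,L)=\Big(\xi-\frac{e^{\pm\eta\tau}-1}{\eta r}\,e^{\eta L}v,\ \ L\pm\tau\Id\Big).$$
These maps preserve Lebesgue measure. They leave $\psi_\omega(y)$ unchanged and multiply $D\psi_\omega(y)$ by $e^{\pm\eta\tau}$. Hence
$$\sqrt{u(\theta)u'(\theta)}=e^{-\eta\tau/2}\sqrt{u(T_-\theta)\,u'(T_+\theta)}.$$
Moreover $T_\pm\theta=\theta\pm\tau w(\theta)+O(\tau^2)$, with $w$ bounded. So $\zeta(T_-\theta)\zeta(T_+\theta)\ge\zeta(\theta)^2-C\tau^2$. Consequently, on the support of $\zeta$,
$$\zeta(\theta)^2\le\sqrt{\tilde p(T_-\theta)\,\tilde p(T_+\theta)}.$$
Apply the Cauchy--Schwarz inequality in $\theta$. Apply it again in the boundedly many other relevant coordinates, using $\zeta^2\le\tilde p$. After normalizing the densities, we get \eqref{e.onestep} with $\gamma=\eta\tau/2-C\tau^2$. This is positive for $\tau$ small.

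Now apply \eqref{e.onestep} at each step, from the last one to the first, to the conditional $\hat\EE$-expectations of the two norms. We obtain
$$\EE\,W(H,y)\le e^{-\gamma n}\max_{j=k,k+1}\hat\EE\big(\mathbf 1_{\{\text{orbit in }U\}}\|\wedge^jDH(y)\|\big).$$
After the first step, the position has density at most $Cr^{-d}$. It is therefore enough to show that, for any composition $H$ of $n$ of our maps,
$$\int_{\{\text{orbit in }U\}}\|\wedge^jDH\|\,d\!\vol\le C_\delta e^{n(h+\delta)}.$$
Use the cover of Lemma~\ref{l.cover}. In the charts along one orbit of an element of the cover, slice this element by planes parallel to the bundle $\bar E$ of index $j$. By Lemma~\ref{l.cones}, the image of each slice lies in a Lipschitz graph inside a ball of radius $\rho$. So it has bounded volume, and the Jacobian on the slice is comparable to $\|\wedge^jDH\|$. Thus each element contributes a bounded amount.
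\end{proof}

\noindent\emph{The choice of $g$.}
Put $\gamma'=\min(\gamma,\kappa)/10$. Let $n_1=\lfloor c\log(1/r)\rfloor$ be such that points at distance $20r$ stay $\sqrt r$-close for $n_1$ iterates of any map of $\cN$. Put
$$n=\lfloor K_1\log(1/r)\rfloor,\qquad n'=n-n_1,\qquad m=K_2n .$$
The large integers $K_1$, $K_2$ and $q$ are chosen in this order, independently of $r$ and $\delta$.

Let $O$ be an $e^{-C_1m}$-dense subset of $U$ with at most $e^{Cm}$ points. Here $C_1$ is such that $e^{-C_1m}(\max\vartheta)^i\le r^3/2$ for $0\le i\le m+n$. For $o\in O$, let $D_o$ be the exponential image of the ball of radius $\rho$ in $\bar E(o)$.

A tuple $(y^1,\dots,y^q)\in D_o^q$ is \emph{fresh} for $g_\omega$ if:
\begin{itemize}
\item[--] during $[0,m]$, the orbit of $y^1$ lies in $U$ and the other orbits stay within $3\rho$ of it;
\item[--] for each $a$ and $m\le i<m+n'$, the point $y^a_i$ is more than $10r$ away from all the points $y^b_l$ with $0\le l<m+n'$ and $(b,l)\ne(a,i)$.
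\end{itemize}
Define
$$Y_o(\omega)=\int_{\text{fresh tuples}}\ \prod_{a=1}^q\Jac\big(Dg_\omega^m|_{T_{y^a}D_o}\big)\,W(g_\omega^{n'},y^a_m)\ dy^1\cdots dy^q.$$

Fix a tuple, and reveal the coordinates of $\omega$ as its orbits meet them. As long as freshness is not violated, the steps after time $m$ use only new coordinates. They are then distributed as in Lemma~\ref{l.convex}. So, given the first $m$ steps, the expectation of the product of the factors $W$ over the fresh event is at most the $q$-th power of the bound in that lemma.

It remains to integrate the Jacobians. Given $\omega$ and $y^1$, the integral in each other variable is bounded, since the image lies in a Lipschitz graph inside a ball of radius $3\rho$. The integral in $y^1$ is at most $e^{Cm}$.

Sum the expectations over $o$ and $k$. We find $\omega$ such that, for all $o$ and $k$,
\begin{equation}\label{e.moment}
Y_o(\omega)^{1/q}\le e^{Cm/q}\,C_\delta r^{-d}e^{n'(h+\delta-\gamma)}.
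\end{equation}
We choose $q$ so that $Cm/q\le\gamma n/10$, and set $g=g_\omega$. Below, $g'$ is so close to $g$ that $d_{C^1}(g,g')<r$ and that, over $m+n$ iterates, orbits differ by less than $r^3$ and Jacobians by a factor less than $2$.

\begin{lemma}\label{l.window}
There is $\gamma_1>0$ such that the following holds for $\delta$ small and then $r$ small. Let $\mu$ be a weak $N$-dominated measure of $g'$, and let $S\subset\supp\mu$ satisfy:
\begin{enumerate}
\item the orbits of $S$ stay $\rho$-close during $[0,m]$, and their chords at time $0$ are vertical;
\item $\|Dg'^{\,m+n-i}|_{E^c(y_i)}\|\ge e^{-\gamma'(m+n-i)}$ for all $y\in S$ and $0\le i\le m+n$;
\item any two orbits of $S$ are more than $\rho/2$ apart at some time in $[m,m+n]$.
\end{enumerate}
Then $\#S\le e^{n(h-\gamma_1)}$.
\end{lemma}
\begin{proof}
By item 2 and \eqref{e.theta},
\begin{equation}\label{e.pliss}
\prod_{i\le l<m+n}\vartheta(y_l)\ge c\,e^{-\gamma'(m+n-i)}.
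\end{equation}
Since $\gamma'<\kappa$, the lifts along $y$ shrink a vertical chord by at most a bounded factor between any time $i$ and the time $m+n$.

\medskip
\noindent\emph{Most tuples are fresh.}
Suppose that a subset of $S$ stays $3\rho$-close during $[m,m+n]$. By the previous remark and item 3, its points are $c\rho$-separated at time $m+n$. So it has boundedly many points.

Fix $i\in[m,m+n')$ and $l\in[0,m+n')$. We count the $y\in S$ such that $y_i$ is within $20r$ of the $l$-th iterate of a given point. We also count those such that $y_i$ is within $20r$ of $y_l$, when $l<i$. In both cases, the orbit on $[i,i+n_1]$ copies, with an error at most $n\sqrt r$, either the given orbit or positions of $y$ before time $i$.

Apply Lemma~\ref{l.cover} on $[m,i]$ and on $[i+n_1,m+n]$. By item 1 and the copying, two such points which belong to the same elements of these two covers stay $3\rho$-close during $[m,m+n]$. Summing over $i$ and $l$, the number of points concerned is at most
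$$\nu=C_\delta(m+n)^2e^{(n-n_1)(h+\delta)}.$$
The ratio $n_1/n$ tends to a positive constant. So $4q^2\nu\le e^{n(h-\gamma_1)}$ for some $\gamma_1\in(0,\gamma/4]$, provided that $\delta\le\gamma_1/2$ and $r$ is small. We may therefore assume that $\#S\ge4q^2\nu$. Then at least half of the tuples in $S^q$ satisfy the second condition of freshness, with $20r$ in place of $10r$.

\medskip
\noindent\emph{The orbits of $S$ are shadowed from one disc.}
Fix $y^*\in S$, and $o\in O$ within $e^{-C_1m}$ of $y^*$. For $y\in S$, item 1 and Lemma~\ref{l.cones} give
$$d(y,y^*)\,e^{\kappa m}\prod_{l<m}\vartheta(y_l)\le C.$$
By \eqref{e.pliss}, for $i\le m+n$ one has $\prod_{l<i}\vartheta(y_l)\le Ce^{\gamma'm+Cn}\prod_{l<m}\vartheta(y_l)$. Hence, if $K_2$ is large,
$$d(y,o)\prod_{l<i}\vartheta(y_l)\le r^3\qquad\text{for }0\le i\le m+n.$$

In the chart at $y$, extend $D_o$ to a global graph over $\bar E$ of slope at most $1/2$. Its images under the lifts of $g'$ along $y$ are global graphs with vertical chords. Consider the point of the graph whose image at time $m+n$ lies in $\bar F$. Its iterates $v_i$ are non-vertical or zero. So $|v_0|\le Cd(y,o)$, and then $|v_i|\le Cr^3$ for all $i$.

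Let $D(y)$ be the set of points of the graph whose image at time $m+n$ lies over the ball of radius $r^2$ in $\bar E$. By the remark after \eqref{e.pliss}, their orbits stay within $Cr^2$ of the orbit of $y$. In particular they are true orbits, starting in $D_o$. The sets $D(y)$ are pairwise disjoint by item 3, and $g'^{\,m+n}(D(y))$ has volume at least $cr^{2k}$.

Along $y$, the ratio $\|\wedge^{k+1}\|/\|\wedge^k\|$ of the derivative over $[m,m+n']$ is comparable to the center derivative. By item 2, it is at least $ce^{-\gamma'n-Cn_1}$. On $D(y)$, each one-step derivative differs from that along $y$ by $o(1)$ as $r\to0$. Using item 3 of Lemma~\ref{l.cones}, and $e^{n_1}\le r^{-c}$, we obtain
$$\int_{D(y)}\Jac\big(Dg^m|_{TD_o}\big)\,W\big(g^{n'},g^m(\cdot)\big)\ge r^Ce^{-\gamma'n},$$
with $C$ independent of $K_1$.

\medskip
\noindent\emph{Conclusion.}
For at least half of the tuples of $S^q$, the product of the sets $D(y^a)$ consists of fresh tuples. So $Y_o(\omega)\ge\frac12(\#S\,r^Ce^{-\gamma'n})^q$. By \eqref{e.moment},
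$$\#S\le C_\delta r^{-C}e^{n(h+\delta-4\gamma/5)}.$$
We choose $K_1$ so that $r^{-C}\le e^{\gamma n/10}$. The right-hand side is then at most $e^{n(h-\gamma_1)}$ for $r$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.rigid}]
Let $\mu$ be a $\chi$-weak $N$-dominated measure of $g'$, with $\chi$ small and $\chi<\gamma'/2$. Call $i$ a \emph{Pliss time} of $y$ if
$$\|Dg'^{\,i-l}|_{E^c(y_l)}\|\ge e^{-\gamma'(i-l)}\qquad\text{for all }0\le l\le i.$$
By Pliss's lemma \cite{Pl}, there is $\alpha>0$, depending only on $\gamma'$ and on a bound for the derivatives, such that a typical point has at least $\alpha L$ Pliss times in $[0,L]$ for all large $L$. Apply Lemma~\ref{l.family}, with $j=k$, to a set on which this is uniform. We get a set $S$.

For each $y\in S$, some residue class modulo $n$ contains at least $\alpha L/n$ Pliss times. After dividing $\#S$ by at most $n2^{L/n+1}$, we may assume that this class, and the set of Pliss times in it, are the same for all $y\in S$.

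Cut $[0,L]$ into windows at the times of this class. We partition $S$ successively, one window at a time, into parts whose orbits are $\rho$-close up to the current time. To refine a part, choose a maximal subset which is $\rho/2$-separated on the next window, and attach each point to a representative which it follows within $\rho/2$. At time $L$, all the parts are single points.

By Lemma~\ref{l.cover}, a part always has at most $C_\delta e^{n(h+\delta)}$ representatives. Now suppose that the window ends at one of the common Pliss times $i\ge m+n$. The representatives are separated on the window. So, for $L$ large, their distances at time $i-m-n$ exceed $e^{-\chi L}$, and their chords at that time are vertical by Lemma~\ref{l.family}. By Lemma~\ref{l.window}, there are at most $e^{n(h-\gamma_1)}$ of them.

Multiplying these bounds and letting $L\to\infty$, we get
$$h_\mu(g')-C_0\chi\le h+\delta-\alpha\gamma_1+\frac{\log(2C_\delta)}n .$$
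Take $\delta\le\alpha\gamma_1/4$, and then $r$ so small that the last term is at most $\alpha\gamma_1/4$. The proposition holds for any small $\gamma_0$ with $(C_0+1)\gamma_0\le\alpha\gamma_1/2$. This number does not depend on $r$, and $d_{C^0}(f,g)\to0$ as $r\to0$.
\end{proof}

\section{Hyperbolicity of the measures of large entropy}

We now combine the three mechanisms.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\cV(M)$ be the set of maps $f$ for which there are $\chi>0$, a real number $h'<h_*(f)$ and a $C^1$ neighborhood with the following property: for every map in the neighborhood, all ergodic measures of entropy greater than $h'$ are $\chi$-hyperbolic.

Since $h_*$ is lower semi-continuous, $\cV(M)$ is open. Since $h_*\le h_{top}$, its elements satisfy the conclusion of the theorem. It remains to show that $\cV(M)$ meets every non-empty open set $\cU$.

By Crovisier's theorem \cite{Cr1}, $\cU$ contains a Morse--Smale diffeomorphism or a diffeomorphism with a transverse homoclinic intersection. A Morse--Smale diffeomorphism belongs to $\cV(M)$, because the ergodic measures of nearby maps are carried by the continuations of finitely many hyperbolic periodic orbits. In the other case, $\cU$ contains a map of positive entropy. By Corollary~\ref{c.usc}, we may then shrink $\cU$ so that $h_*>0$ on it.

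Let $\cU_1,N_1,\chi_1,h_1$ be given by Corollary~\ref{c.free}. The continuity points of the semi-continuous function $h_*$ are dense, so we can choose one of them, $f\in\cU_1$. By Corollary~\ref{c.usc},
$$h:=h_{top}(f)=h_*(f)>\max(h_1,0).$$
Only measures of entropy greater than $h/2$ matter below. For $\chi\le\chi_1$ small, such a measure is either $\chi$-hyperbolic or $\chi$-weak, and in the second case it is also $\chi_1$-weak.

Take $f_0=f$ as the reference map. Let $\cN'$ be given by Proposition~\ref{p.edge} for $f$ and $N_1$. Choose $t\in(0,h)$ so small that the maps which are $C^0$ close to $f$ and have cost at most $Ct^2$ lie in the interior of $\cU_1\cap\cN'$. Let $N_2$ be given by Proposition~\ref{p.gain} for $t$, and fix a small $\chi<t/(16d)$. There are two cases.

\medskip
\noindent\emph{Case 1: arbitrarily $C^1$ close to $f$, there are maps having a $\chi$-weak measure of entropy greater than $h-t/16$ which is not $N_2$-dominated.}
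Proposition~\ref{p.gain} gives $g\in\cU_1\cap\cN'$, arbitrarily $C^0$ close to $f$, with $h_*(g)>h+t/8$.

Consider a map close to $g$ and a $\chi'$-weak measure of entropy greater than $h/2$, with $\chi'$ small. If it is $N_1$-free, its entropy is at most $h_1$. Otherwise its entropy is at most $h+t/16$, by Proposition~\ref{p.edge}. Hence $g\in\cV(M)$.

\medskip
\noindent\emph{Case 2: on some neighborhood $\cU_2\subset\cU_1$ of $f$, every $\chi$-weak measure of entropy greater than $h-t/16$ is $N_2$-dominated.}
Apply Proposition~\ref{p.rigid} to $N_2$ and $\cU_2$, and put $\gamma_2=\min(\gamma_0,\chi)$. We get $g\in\cU_2$, arbitrarily $C^0$ close to $f$. For every map close to $g$, all ergodic measures of entropy greater than $h-\gamma_2$ are $\gamma_2$-hyperbolic.

The number $\gamma_2$ does not depend on $d_{C^0}(f,g)$, and $h_*$ is lower semi-continuous for the $C^0$ topology. So we may choose $g$ with $h_*(g)>h-\gamma_2$. Again $g\in\cV(M)$.
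\end{proof}

\end{document}
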